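\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\e}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\PConf}{PConf}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\tr}{tr}

\title{Distributions of unramified extensions of function fields at the bad primes}
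\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sawin and Wood found the limiting distribution of the prime-to-$|\Gamma|$ part of the Galois group of the maximal unramified extension of a random $\Gamma$-extension of $\F_q(t)$. We prove that a limiting distribution exists when the primes dividing $|\Gamma|$ are included. The result holds for every finite group $\Gamma$, covers all finite quotients of order prime to $q$, and keeps track of the Artin--Verdier fundamental class. At the new primes the moments are usually infinite, and an entropy criterion decides which groups occur. For example, a random quadratic extension has an unramified $A_5$-extension with limiting probability $1$, and an unramified $\SL_2(\F_5)$-extension with limiting probability $1-e^{-1/120}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a nontrivial finite group and let $k=\F_q(t)$. Write $E_\Gamma(q^m)$ for the set of Galois extensions $K/k$, with an isomorphism $\Gal(K/k)\cong\Gamma$, that are split at $\infty$ and whose ramified primes have total degree $m$. Let $K^{\mathrm{un}}$ be the maximal unramified extension of $K$ that is split above $\infty$. Sawin and Wood \cite[Theorem 1.4]{SW} determined the distribution of the prime-to-$|\Gamma|$ quotients of $\Gal(K^{\mathrm{un}}/K)$ as the conductor and then $q$ tend to infinity. The purpose of this paper is to remove the restriction on the order of the quotients.

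The difficulty is already visible for class groups of quadratic fields. By genus theory, the $2$-rank tends to infinity with the number of ramified primes. So the limiting group is not finitely generated, its moments are infinite, and the moment method of \cite{SWmom} does not apply. Nevertheless $\Z/4$ is a quotient with probability strictly between $0$ and $1$. For class groups one can follow Gerth \cite{Gerth} and discard the genus part by passing to $2\,\mathrm{Cl}(K)$. For a nonabelian group there is no evident part to discard. The following consequence of our results shows what can happen.

\begin{theorem}\label{T:sample}
Choose $K$ uniformly from $E_{\Z/2}(q^m)$, and let $q,m\to\infty$ in any manner with $m$ even.
\begin{enumerate}
\item Let $H$ be a finite group generated by involutions, such as a nonabelian simple group, and keep $q$ prime to $2|H|$. The probability that $H$ is a quotient of $\Gal(K^{\mathrm{un}}/K)$ tends to $1$.
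\item Keep $q$ prime to $30$. The probability that $\SL_2(\F_5)$ is a quotient of $\Gal(K^{\mathrm{un}}/K)$ tends to $1-e^{-1/120}$.
\end{enumerate}
\end{theorem}

\subsection{The main theorems}

Fix a finite set $\cP$ of primes containing those that divide $|\Gamma|$. A \emph{$\cP$-number} is a product of powers of these primes, and a \emph{$\cP$-group} is a finite group whose order is a $\cP$-number. Fix $\hat q\in\prod_{\ell\in\cP}\Z_\ell^\times$ and $\hat m\in\hat\Z$, which record congruence conditions on $q$ and $m$. Fix also a $\cP$-number $n$ with $\hat q\equiv1\bmod n$.

An \emph{oriented extension} $\mathbf G$ is an exact sequence of $\cP$-groups $1\to H\to G\to\Gamma\to1$ together with a class $s\in H_3(H,\Z/n)$. We do not assume that $|H|$ is prime to $|\Gamma|$, or that the sequence splits. A surjection $\Gal(K^{\mathrm{un}}/k)\to G$ over $\Gamma$ defines an unramified $H$-cover of the curve $C$ with function field $K$. After choosing a generator of $\mu_n$, this gives a map $H^3(H,\Z/n)\to H^3(C,\mu_n)=\Z/n$. The corresponding element of $H_3(H,\Z/n)$ is the \emph{Artin--Verdier fundamental class} of \cite{SW}. Let $X_{\mathbf G}(K)$ be the number of surjections with class $s$, and let $X_G(K)$ be the total number of surjections. We view these as elements of the compact space $\overline{\mathbb N}=\{0,1,2,\dots,\infty\}$.

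\begin{theorem}\label{T:main}
Let $q,m\to\infty$, at arbitrary relative rates, with $q\to\hat q$, $m\to\hat m$ and $E_\Gamma(q^m)\neq\emptyset$. For $K$ uniform in $E_\Gamma(q^m)$, the random variables $X_{\mathbf G}(K)$, as $\mathbf G$ ranges over all oriented extensions, converge jointly in distribution. The limit depends only on $\Gamma,\cP,n,\hat q,\hat m$. The same holds for $K$ uniform in $\bigcup_{m\le b}E_\Gamma(q^m)$, with $b\to\infty$ and $b\to\hat m$.

In particular, for any $\cP$-groups $H_1,\dots,H_r$, the numbers of surjections $\Gal(K^{\mathrm{un}}/K)\to H_i$ have a joint limiting distribution on $\overline{\mathbb N}^r$.
\end{theorem}

On extensions with $|H|$ prime to $|\Gamma|$, the limit is necessarily the one given by the Sawin--Wood measure. In general it is produced by a recursion, whose first step we now describe.

A \emph{type} of degree $d$ in $G$ is a pair $(g,\phi)\in G^2$ with $\phi g\phi^{-1}=g^{q^d}$. It records inertia and Frobenius at a prime of degree $d$. Let $\tau_0$ be uniform among the types in $\Gamma$ with $g\ne1$ and with $d$ in one period of $q^d\bmod|G|$. Call a type in $G$ over $\tau_0$ \emph{allowed} if $g$ has the same order as its image in $\Gamma$. For a quotient $Q=G/N$ with $N\subseteq H$, let $H_Q=H/N$. Let $\lambda_Q(\tau_0)$ be the number of images in $Q$ of allowed types over $\tau_0$, divided by $|H_Q|$. We call $Q\neq\Gamma$ \emph{critical} if $\lambda_Q$ is identically $1$. For $H\ne1$, put
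\[
\Delta(G)=\max_\tau\ \min_{Q\ne\Gamma}\ \bigl(\mathsf H(\tau_Q\mid\tau_0)-\log|H_Q|\bigr).
\]
Here $\tau$ ranges over random allowed lifts of $\tau_0$, its image in $Q$ is $\tau_Q$, and $\mathsf H$ is conditional entropy. In \S\ref{S:obstruction} we define a finite group $E$ and an obstruction $\ob(K)\in\Hom(E,\Q/\Z)$ that vanishes whenever $X_G(K)>0$.

\begin{theorem}\label{T:criterion}
Take limits as in Theorem~\ref{T:main}, and let $H\neq1$. If some $\tau_0$ has no allowed lift, then $X_G=0$ with limiting probability $1$. Otherwise the probability that $\ob(K)=0$ has a limit $p_G$, which is $0$ or the reciprocal of a divisor of $|E|$, and the following hold.
\begin{enumerate}
\item If $\Delta(G)<0$, then $X_G=0$ with limiting probability $1$.
\item If $\Delta(G)>0$, the limit of $X_G$ is $\infty$ with probability $p_G$, and is $0$ otherwise.
\item More generally, if $G$ has no critical quotient, the limit of $X_G$ is supported on $\{0,\infty\}$. The mass at $\infty$ is $p_G$ times the Gaussian measure of a polyhedral cone.
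\item If the inertia elements of allowed types generate $G$, then
\[
\mathbb E\Bigl(X_G(K)\prod_{v\text{ ramified in }K}\lambda_G(\tau_{K,v})^{-1}\Bigr)\longrightarrow\frac{p_G\,|E|}{|\Hom(H/[H,G],\F_q^\times)|},
\]
where $\tau_{K,v}$ is the type of $K$ at $v$.
\end{enumerate}
\end{theorem}

When $|H|$ is prime to $|\Gamma|$, every $Q\neq\Gamma$ is critical. Thus the case treated in \cite{SW} lies on the boundary $\Delta=0$, and (4) extends the large $q$ limit of \cite[Theorem 1.2]{SW}, summed over orientations.

Two restrictions of \cite[Theorem 1.4]{SW} remain: $q$ tends to infinity, and the characteristic is excluded. Convergence for fixed $q$ is open even for the odd part of class groups of quadratic extensions \cite{Ell}. We also do not give a single closed formula for the limit.

\subsection{Relation with prior work}

At primes not dividing $|\Gamma|$, the work of Sawin and Wood builds on \cite{EVW,LWZB,LL1}. Willyard \cite{Willyard} has since proposed a model over general base fields, again at those primes.

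At primes dividing $|\Gamma|$, Fouvry and Kl\"uners \cite{FK} and Smith \cite{Smith} proved Gerth's predictions for quadratic number fields. For abelian $\Gamma$, Liu \cite{Liu} conjectured distributions for certain submodules of the class group and computed weighted moments over function fields; see also \cite{KL}. The normalization in Theorem~\ref{T:criterion}(4) is in the same spirit. Wood \cite{Wood19} predicted which nonabelian moments of quadratic fields are infinite. The closest predecessors of our results are due to Alberts and Klys \cite{AK} and Klys \cite{Klys}. For quadratic number fields and $G$ a central extension of $\F_2^r$ by $\F_2$, they found the distribution of a normalization of $X_G$, and deduced the density of fields for which $G$ occurs.

Our topological input is the work of Landesman and Levy \cite{LL1,LL2}. The sum over Brauer classes in our main terms has the form predicted by Loughran and Santens \cite{LS}. Our obstruction is related to the Cassels--Tate pairing of \cite{MS} and the arithmetic Chern--Simons invariant of \cite{CKKPY}.

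\subsection{Ideas of the proof}

We first count $G$-extensions with an arbitrary weight on the type at each ramified prime. Stable homology gives such a count only when the conductor has a fairly regular factorization and each inertia class occurs often. We control the other extensions by a sharp upper bound, modeled on the method of Erd\H os and Shiu \cite{Erdos,Shiu}.

Choosing the weights lets us count surjections whose types have prescribed frequencies. Such surjections should exist when their expected number is large in \emph{every} quotient of $G$. This resembles the criterion for a random graph to contain a given subgraph \cite{Bol}, and we prove it by a second moment argument.

If $G$ has a critical quotient, we choose a minimal one. The number of surjections onto it is bounded in probability. We list all of them, adjoin them to $K$, and start again with smaller kernels. To know that the list is complete we must solve a one-dimensional moment problem. In one case the moments grow too fast and we need a parity theorem, as happens in \cite{SW3}.

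\subsection{Notation}

All limits are taken along a sequence $(q,m)$ with $q,m\to\infty$, $q\to\hat q$ and $m\to\hat m$. Two such sequences can be interleaved, so a limit that exists along all of them is independent of the sequence. We write $\e(x)=e^{2\pi ix}$. The letter $D$ denotes a squarefree monic polynomial in $\F_q[t]$, with $\omega(D)$ prime factors. Let $\mu$ be the group of roots of unity in $\overline\F_q$ whose order is a $\cP$-number. We fix compatible generators of its finite subgroups, and these normalize generators of tame inertia.

From now on a \emph{group} $G$ is a $\cP$-group with an action of $\hat\Z=\langle\sigma\rangle$, and subgroups and homomorphisms respect $\sigma$. We put $G^+=G\rtimes\hat\Z$, which acts on $\mu$ through $\sigma\mapsto q$. The action on $G$ is trivial in our applications, except for the auxiliary group of Lemma~\ref{L:auxiliary}. A \emph{$G$-cover} unramified outside $D$ is a homomorphism $f\colon\pi_1(\mathbb P^1-D)\to G^+$ that respects the degree maps to $\hat\Z$ and sends a fixed Frobenius element at $\infty$ to $\sigma$. It is \emph{connected} if it is surjective. Thus $E_\Gamma(q^m)$ is a set of connected $\Gamma$-covers.

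We use local duality, the local Euler characteristic formula, reciprocity and Poitou--Tate duality as in \cite[Chapters VII and VIII]{NSW}.

\subsection{Outline of the paper}

Section~\ref{S:types} defines types, lifting problems and the obstruction. Section~\ref{S:Hurwitz} counts points on Hurwitz schemes, and Section~\ref{S:weights} deduces the count with arbitrary weights. Section~\ref{S:moments} computes first and second moments. Section~\ref{S:measures} proves a general convergence theorem, from which Section~\ref{S:main} derives the theorems above.

\section{Types and the obstruction}\label{S:types}

\subsection{Types and weights}

The group $G^+$ acts on the set $G$ by $h*g=hg^{q^{-\deg h}}h^{-1}$. A \emph{type} of degree $d\geq1$ is a pair $\tau=(g,\phi)\in G\times G\sigma^d$ with $\phi*g=g$. We call $g$ its \emph{inertia}, and call $\tau$ \emph{ramified} if $g\ne1$. A type is the same as a degree-preserving homomorphism to $G^+$ from the local Galois group at a prime $v$ of degree $d$. A cover $f$ has a type $f_v$, well defined up to the equivalence generated by $(g,\phi)\sim(h*g,h\phi h^{-1})$ and $(g,\phi)\sim(g,\phi g)$.

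A \emph{weight} is a function on equivalence classes of types. We write $z(f|D)=\prod_{v\mid D}z(f_v)$. A weight is \emph{periodic} if it depends only on the image of the type in $G\rtimes\Z/M$ for some $M$, which we enlarge freely. A nonnegative periodic weight, or a set of types, is \emph{generating} if the inertia in its support generates $G$. For a surjection $\pi$ with kernel $N$, define
\[
\pi_*z(\tau_0)=\frac1{|N|}\sum_{\tau\mapsto\tau_0}z(\tau).
\]
The pushforward to the trivial group is a function of the degree, which we denote by $\bar z(d)$.

For $\beta\in H^2(G^+,\mu)$, let $\beta(\tau)=\inv(\tau^*\beta)$. Up to a universal sign, this is the element $\tilde\phi\tilde g\tilde\phi^{-1}\tilde g^{-q^d}$ of $\mu\subset\Q/\Z$, computed with lifts to the extension defined by $\beta$. It is a periodic weight, and reciprocity gives $\sum_{v\mid D}\beta(f_v)=0$ for every cover.

The groups $H^i(G^+,\mu)$ with $i\geq1$ are finite and killed by $|G|^2$. Hence the groups used below in degrees $2$ and $3$, including the relative ones, are images of cohomology with coefficients in $\mu_a$ inside cohomology with coefficients in $\mu_{a^2}$, for a fixed $\cP$-number $a$. So these groups, their representing cocycles, and the weights $\beta(\tau)$ are eventually constant along our sequence. We treat all such finite data as fixed.

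\subsection{Lifting problems}\label{S:obstruction}

A \emph{lifting problem} $P$ consists of a surjection $G\to B$ with kernel $H$ and a periodic set $A$ of types of $G$, stable under equivalence. We call the types in $A$ \emph{allowed}. An \emph{intermediate quotient} is a quotient $Q=G/N$ with $N\subseteq H$. It is \emph{strict} if it is neither $B$ nor $G$. Let $H_Q=H/N$, let $A_Q$ be the image of $A$ in $Q$, and let $\lambda_Q$ be the pushforward to $B$ of the indicator of $A_Q$. We call $Q\ne B$ \emph{critical} if $\lambda_Q=1$ on $A_B$.

Let $f_0$ be a $B$-cover unramified outside $D$, with types in $A_B$ at the primes of $D$. A \emph{lift} of $f_0$ is a $G$-cover over $f_0$ that is unramified outside $D$ and has allowed types at the primes of $D$.

Let $R=H^3(B^+,G^+;\mu)$. Its elements are represented by pairs $\eta=(\alpha,\beta)$, where $\alpha$ is a $3$-cocycle on $B^+$ and $\beta$ is a $2$-cochain on $G^+$ with $d\beta=\alpha$. With $H^\vee=\Hom(H,\mu)$, the Hochschild--Serre spectral sequence gives an exact sequence
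\begin{equation}\label{E:HS}
0\to H^1(B^+,H^\vee)\to R\to H^2(H,\mu)^{B^+}\to H^2(B^+,H^\vee).
\end{equation}
For types $\tau,\tau'$ over the same $\tau_0$, put $\eta(\tau,\tau')=\inv(\tau^*\beta-\tau'^*\beta)$. Their difference $\tau-\tau'$ is a local cocycle with values in $H^{\mathrm{ab}}$. For $\eta\in H^1(B^+,H^\vee)$, the number $\eta(\tau,\tau')$ is, up to sign, the local pairing of $\tau-\tau'$ with $\tau_0^*\eta$. Define
\[
E=E(P)=\{\eta\in R:\eta(\tau,\tau')=0\text{ for all allowed }\tau,\tau'\text{ over the same type}\},
\]
and put $\gamma=\gamma(P)=1/|H^0(B^+,H^\vee)|$.

Since $\mathbb P^1-D$ is affine, $f_0^*\alpha=d\vartheta$ for a cochain $\vartheta$ on its fundamental group. For $\eta\in E$, choose allowed lifts $\tau_v$ of the types of $f_0$ and set
\[
\ob(f_0)(\eta)=\sum_{v\mid D}\inv_v(\tau_v^*\beta-\vartheta).
\]
This is independent of the $\tau_v$ by the definition of $E$, and of $\vartheta$ by reciprocity. If $f_0$ has a lift $f$, connected or not, then taking $\vartheta=f^*\beta$ shows that $\ob(f_0)=0$.

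Let $\cB$ be the group of $B^+$-equivariant pairings $H^{\mathrm{ab}}\times H^{\mathrm{ab}}\to\mu$ with the following property: over each $\tau_0$, any two differences of allowed types have zero local cup product. Let $P^{(r)}=(G^{(r)}\to B,A^{(r)})$ be the $r$th fiber power of $P$ over $B$.

\begin{lemma}\label{L:Kunneth}
There is an exact sequence $0\to E^r\to E(P^{(r)})\to\cB^{\binom r2}$.
\end{lemma}

\begin{proof}
By \eqref{E:HS} and the K\"unneth formula for $H^2(H^r,\mu)$, an element of $R(P^{(r)})$ determines one equivariant pairing for each pair of factors. The elements whose pairings all vanish form $R^r$. Such an element lies in $E(P^{(r)})$ exactly when it lies in $E^r$.

It remains to see that the pairings of an element of $E(P^{(r)})$ lie in $\cB$. Over a local Galois group, an allowed type splits the extension. There the element is a sum of classes from single factors and of the cup product classes of its pairings. Vary the types in two of the factors and take the mixed second difference of the invariant. Only the cup product for that pair survives, so it must vanish.
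\end{proof}

\begin{lemma}\label{L:duality}
Let $b\in\cB$ be nonzero, and let $Q_1,Q_2\neq B$ be the quotients of $G$ by its left and right kernels in $H$. Then $\lambda_{Q_1}\lambda_{Q_2}\le1$. Suppose moreover that $Q_1=Q_2=G$ is critical. Then the allowed types over each $\tau_0$ form a coset of the preimage in $Z^1(k_v,H)$ of a subgroup $L\subseteq H^1(k_v,H)$, and $L$ is its own orthogonal complement.
\end{lemma}

\begin{proof}
Put $V_i=H_{Q_i}$, and let $L_i\subseteq H^1(k_v,V_i)$ be generated by the differences of allowed types. Its preimage in $Z^1$ has order $|L_i||V_i|/|H^0(V_i)|$, so $\lambda_{Q_i}\le|L_i|/|H^0(V_i)|$. The $L_i$ are orthogonal, so $|L_1||L_2|\le|H^1(V_1)|=|H^0(V_1)||H^0(V_2)|$. In the critical case, all of these inequalities are equalities.
\end{proof}

The next construction will be used to prove that the obstruction is equidistributed.

\begin{lemma}\label{L:auxiliary}
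For each $\alpha\in H^3(B^+,\mu)$ there is a surjection $G'\to B$ with abelian kernel such that:
\begin{enumerate}
\item $\alpha$ vanishes on $G'^+$;
\item every type of $B$ lifts to $G'$;
\item if $\eta\in H^3(B^+,G'^+;\mu)$ vanishes on all pairs of lifts of each unramified type, then $\eta=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $B_M=B\rtimes\Z/M$ and $V_{a,M}=\mathrm{Map}(B_M,\mu_a)/\mu_a$. Then $V_{a,M}^\vee=I_M/a$, where $I_M$ is the augmentation ideal of $\Z[B_M]$. Choose $a_0,M_0$ so that $\alpha$ comes from a class $\xi$ in $H^3(B_{M_0},\mu_{a_0})=H^2(B_{M_0},V_{a_0,M_0})$. Let $a$ be $a_0$ times the $\cP$-part of $|B_{M_0}|$, and let $M=aM_0$. Let $G'^+$ be the extension of $B^+$ given by the image of $\xi$ in $H^2(B^+,V_{a,M})$. Then (1) holds.

Let $\tau$ be a type with image $J$ in $B_{M_0}$. A $J$-invariant of $I_{M_0}/a$ is the norm of an element of $\Z/a[B_{M_0}]$. The augmentation of that element is killed by $|J|$, so it is divisible by $a_0$. Hence the invariant reduces to a norm from $I_{M_0}/a_0$. The class $\tau^*\xi$ vanishes on the kernel of the map to $J$, so it pairs trivially with norms, by the projection formula. By local duality it vanishes with coefficients in $V_{a,M_0}$. This proves (2).

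For (3), take first the type $(1,\sigma^d)$ with $d$ highly divisible. Its lifts correspond to all pairs of elements of $V_{a,M}$, and $\eta$ evaluates its commutator pairing on them. So $\eta$ has zero image in $H^2(V_{a,M},\mu)$, and lies in $H^1(B^+,I_M/a)$. By local duality, $\eta$ vanishes on $\langle\sigma^M\rangle$ and on $\langle\sigma\rangle$. The first fact and Shapiro's lemma show that $\eta$ dies in $H^1(B^+,\Z/a[B_M])$. So it is the coboundary of some $c\in\Z/a$. The second fact shows that $c$ is the augmentation of a $\sigma$-invariant element. Hence $c\in M\Z/a=0$.
\end{proof}

\section{Hurwitz schemes}\label{S:Hurwitz}

In this section $n$ denotes a number of marked points.

\subsection{Definition of the schemes}

Let $\Hur=\Hur_n(G)$ parametrize the following data: distinct points $x_1,\dots,x_n\in\mathbb A^1$; a geometrically connected $G$-cover of $\mathbb P^1$ unramified outside them; and a point of the cover above each of $x_1,\dots,x_n,\infty$. It is obtained from the usual Hurwitz schemes \cite[\S11]{LWZB} by ordering and marking points. It is finite \'etale over the ordered configuration space $\PConf_n$ over $\Z[1/|G|]$. The inertia generator $g_i\in G$ at the point above $x_i$ is its \emph{label}, and may be trivial. Let $\Hur_{\mathbf g}$ be the geometric locus with labels $\mathbf g$.

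The group $\mathcal W=G\wr S_n$ acts by moving and permuting the marked points. Let $F$ be Frobenius, twisted by $\sigma$. Then the $F$-stable $\mathcal W$-orbits are the pairs $(D,f)$, where $\deg D=n$ and $f$ is a connected cover unramified outside $D$. If $w\in\mathcal W$ and $wF$ fixes $\mathbf g$, each cycle of $w$ determines a type. It consists of a label on the cycle and the product of the coordinates of $w\sigma$ around the cycle. At a fixed point of $wF$, these are the types of $f$. So for a function $\psi$ of the types we have
\begin{equation}\label{E:Burnside}
\sum_{D,f}\psi=\frac1{|\mathcal W|}\sum_{w\in\mathcal W}\ \sum_{\mathrm{Fix}(wF,\,\Hur)}\psi .
\end{equation}

\subsection{Components and homology}

A rack is a set $c$ with an operation such that $(x,y)\mapsto(x\triangleright y,x)$ defines braid group actions on tuples. Its \emph{components}, or colors, are its orbits on itself. Let $\mathrm{CHur}^c_{n_1,\dots,n_r}$ be the cover of configuration space given by the tuples that generate $c$ and have $n_i$ entries in the $i$th component $c_i$. Let $c/c_1$ be the rack of orbits of the action of $c_1$.

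\begin{theorem}[{Landesman--Levy \cite[Theorem 1.4.1]{LL1}, \cite[Theorem 1.4.6]{LL2}}]\label{T:LL}
There are constants $I,J$, depending only on $|c_1|$ and the largest order of an element of $c_1$ acting on $c$, such that the following hold for $n_1>Ii+J$.
\begin{enumerate}
\item Appending an element of $c_1$ induces an isomorphism $H_i(\mathrm{CHur}^c_{n_1,\dots,n_r})\to H_i(\mathrm{CHur}^c_{n_1+1,\dots,n_r})$.
\item The map from a component of $\mathrm{CHur}^c_{n_1,\dots,n_r}$ to its image in $\mathrm{CHur}^{c/c_1}_{n_1,\dots,n_r}$ is an isomorphism on $H_i(-,\Q)$.
\end{enumerate}
\end{theorem}

It is important for us that $I$ and $J$ do not depend on the number of colors.

We use the following form of the lifting invariant \cite{Wood21}. Let $\mathcal E$ be the group of isomorphism classes of central extensions of $G$ by $\mu$ equipped with lifts $\tilde g_i$ of the labels. Changing the lifts gives an exact sequence
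\[
\Hom(G,\mu)\to\mu^n\to\mathcal E\to H^2(G,\mu)\to0 .
\]
Consider a geometric point of $\Hur_{\mathbf g}$ and an element of $\mathcal E$. The monodromy on the punctured affine line lifts uniquely to the central extension with inertia $\tilde g_i$ at the marked points. The inverse of the resulting inertia at $\infty$ defines a homomorphism $\Lambda\colon\mathcal E\to\mu$ extending the sum map on $\mu^n$. It is constant on components.

\begin{lemma}\label{L:components}
There is a constant $C=C(G)$ with the following property. Let $I_1,\dots,I_s$, with $s\le|G|$, be disjoint sets of at least $u>C$ indices, on each of which $\mathbf g$ is constant. Let $N$ be the normal closure of these $s$ labels. Let $\mathfrak S$ and $\mathfrak A$ be the products of the symmetric and alternating groups of the $I_j$. Then over $\mathbb C$:
\begin{enumerate}
\item Every component of $\Hur_{\mathbf g}$ is stable under $\mathfrak S$.
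\item At most $C$ of these components lie over any component of $\Hur_n(G/N)$.
\item If $N=G$, then $\Lambda$ is a bijection from the components to the homomorphisms $\mathcal E\to\mu$ extending the sum map.
\item If a component $Z$ has image $Z'$ in $\Hur_n(G/N)$, then $H^i(Z',\Q)^{\mathfrak A}=H^i(Z,\Q)^{\mathfrak A}$ for $i<u/C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Form a rack with one color $G/\langle g\rangle$ for each $I_j$ and one for each remaining index, where $g$ is the corresponding label. Put $\partial(h\langle g\rangle)=hgh^{-1}$ and $x\triangleright y=\partial x\cdot y$. Then $\Hur_{\mathbf g}/\mathfrak S$ corresponds to the tuples whose images under $\partial$ generate $G$ and have product $1$. Call the entries belonging to the remaining indices \emph{singletons}, and place them at the right end.

For (1)--(3) we adapt the argument of Conway and Parker \cite[Appendix]{FV}. A \emph{block} is a run of $|G|$ equal entries. Its product is trivial, so it can be moved through the tuple without changing any entry. Carrying an entry $x$ around a block multiplies the block by $\partial x$ and changes nothing else. Suppose some color has more than $|G|^2$ entries outside blocks. Then one element occurs more than $|G|$ times among them, and we can collect a new block at the left end while leaving one copy behind. The entries outside blocks still generate $G$, so each block can be given any value in its color. Repeating this leaves boundedly many non-singleton entries outside blocks.

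Exchanging two adjacent equal entries fixes the tuple. We can give a block the value of any other entry of its color, bring it next to that entry, make such an exchange, and undo the first two steps. The resulting transpositions generate $\mathfrak S$, proving (1).

Now take an entry $y$ of a block, pass it over all entries up to a chosen singleton, and bring it back underneath. This multiplies that singleton and the singletons to its left by $\partial y$, and fixes those to its right. Collecting blocks again does not affect the singletons. Working from right to left, we can therefore move each singleton anywhere in its $N$-orbit. These orbits are determined by a point of $\Hur_n(G/N)$. Once the singletons and blocks have fixed values, only boundedly many tuples remain. This proves (2).

Suppose $N=G$. We may fix all singletons and assume that the other entries include every element of the union $c'$ of their colors. Let $U$ be the group generated by $c'$ with relations $xyx^{-1}=x\triangleright y$. It is obtained from the monoid of braid orbits by inverting one central element, the product of all blocks. So Theorem~\ref{T:LL}(1) with $i=0$ identifies the generating orbits of each large multidegree with a coset of $[U,U]$. Since $U\to G$ is a central extension, the kernel of $[U,U]\to G$ is a quotient of $H_2(G,\Z)$. Also $U$ surjects onto a Schur cover of $G$, by $h\langle g\rangle\mapsto h\tilde gh^{-1}$. Hence if $\prod g_i\in[G,G]$, there are exactly $|H_2(G,\Z)|$ components. They are distinguished by the product of the lifted entries in the Schur cover, and so by $\Lambda$. If $\prod g_i\notin[G,G]$ there are no components. In both cases this is the number of extensions of the sum map, proving (3).

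For (4) we dominate the cover by another Hurwitz space, as in \cite[\S4.5]{SW}. Replace the color of each $I_j$ by $G/\langle g\rangle\times\Z/2$. Let its elements act as before, and in addition add $1$ to the second coordinate of elements of their own color. This is still a single component, and a tuple generating $G$ generates the enlarged rack. A braid changes the sum of the second coordinates in color $j$ by the parity of its permutation of $I_j$. We therefore get finite coverings of connected spaces
\[
\tilde Z\to Z/\mathfrak A\to Z'/\mathfrak A\to Z'/\mathfrak S,
\]
where $\tilde Z$ is a component for the enlarged rack. Taking the quotient by the $s$ enlarged colors in turn gives the rack of $Z'/\mathfrak S$. By Theorem~\ref{T:LL}(2), the composite is an isomorphism on rational cohomology in the stated range. Each map is injective on rational cohomology, so each is an isomorphism.
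\end{proof}

\subsection{Counting points in characteristic $p$}

Work over the Witt vectors of $\overline\F_q$. The geometric special and generic fibers of a finite \'etale cover of $\PConf_n$ have the same components and the same cohomology, functorially in the cover; see \cite[Proposition 7.7]{EVW} and \cite[\S4.6]{SW}. So Lemma~\ref{L:components} holds over $\overline\F_q$.

\begin{lemma}\label{L:fixed}
In the setting of Lemma~\ref{L:components}(3), suppose that $wF$ fixes $\mathbf g$ and has types $\tau_v$. The number of components of $\Hur_{\mathbf g}$ fixed by $wF$ is
\[
\frac1{|H^1(G^+,\mu)|}\sum_{\beta\in H^2(G^+,\mu)}\e\Bigl(\sum_v\beta(\tau_v)\Bigr).
\]
\end{lemma}

\begin{proof}
View labels and their lifts as homomorphisms from tame inertia. Then $\Lambda$ is canonical, and hence equivariant for $\Theta=wF$. Here $\Theta$ acts by a permutation on $\mu^n$ and trivially on the target of $\Lambda$, because the two Tate twists cancel. So an invariant extension of the sum map exists exactly when $\sum a_i=0$ for all $a\in\mu^n$ mapping into $(\Theta-1)\mathcal E$. In that case there are $|H^2(G,\mu)^\sigma|$ invariant extensions.

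To write $a$ as $(\Theta-1)(\tilde G,\tilde g)$ is to give a lift of $\sigma$ to $\tilde G$, acting by $q$ on $\mu$, for which $\Theta\tilde g$ and $\tilde g$ differ by $a$. Such a lift defines a class $\beta\in H^2(G^+,\mu)$, and every class arises in this way. The sum of the $a_i$ around a cycle is the discrepancy between $\tilde\phi\tilde g\tilde\phi^{-1}$ and $\tilde g^{q^d}$, in the appropriate Tate twist. Thus $\sum a_i=\pm\sum_v\beta(\tau_v)$. Finally, $|H^2(G^+,\mu)|=|H^2(G,\mu)^\sigma|\,|H^1(G^+,\mu)|$ by Hochschild--Serre.
\end{proof}

Fix a period $M$ for the types of $G$. A \emph{module} is a complex representation $\varrho=\bigoplus_{g\in G}\varrho_g$ of $G\rtimes\Z/M$ with $h\varrho_g=\varrho_{h*g}$ and with $g$ acting trivially on $\varrho_g$. Its \emph{trace} is the weight $\tr\varrho\colon(g,\phi)\mapsto\tr(\phi\mid\varrho_g)$. There are finitely many irreducible modules, and their traces span the weights in each degree. The indicator of the types with inertia in a given $G^+$-orbit is such a trace.

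A function of a polynomial $D$ of degree $n$ and of types $\tau_v$ at its primes has \emph{complexity at most $C$} if it is a linear combination, with coefficients of total absolute value at most $e^{Cn}$, of functions
\begin{equation}\label{E:basic}
\sum_{\substack{D=D_1\cdots D_r\\ \deg D_i=n_i}}\ \prod_{i}\prod_{v\mid D_i}\epsilon_i\tr\varrho_i(\tau_v),
\qquad\text{where }\sum_in_i\log\frac n{n_i}\le Cn,
\end{equation}
the $\varrho_i$ are irreducible, and $\epsilon_i=\pm1$.

\begin{proposition}\label{P:count}
Let $c\subseteq G-\{1\}$ be $G^+$-stable, let $N=\langle c\rangle$, and fix $C,\epsilon>0$. Let $\sum^*$ restrict to the terms in which each orbit in $c$ is the inertia at primes of total degree at least $\epsilon n$. There is $\delta>0$ such that the following hold when $q$ and $n$ are large and $\psi$ has complexity at most $C$.
\begin{enumerate}
\item If $\psi\ge0$, then, with $f_0$ ranging over connected $G/N$-covers and $\tau$ over lifts of their types,
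\[
{\sum_{D,f}}^*\psi\ll\sum_{D,f_0}|N|^{-\omega(D)}\sum_\tau\psi+q^{(1-\delta)n}.
\]
\item If $N=G$, then
\[
{\sum_{D,f}}^*\psi=\frac1{|H^1(G^+,\mu)|}\sum_\beta\sum_D|G|^{-\omega(D)}{\sum_\tau}^*\psi\,\e\Bigl(\sum_v\beta(\tau_v)\Bigr)+O(q^{(1-\delta)n}).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Restrict $\Hur$ to the labels for which each $G$-conjugacy class in $c$ occurs at least $\epsilon n/|G|$ times and each orbit occurs at least $\epsilon n$ times. Frobenius permutes the classes in an orbit transitively, so this gives exactly the terms of $\sum^*$. Let $Y$ be the disjoint union, over the components $Z$, of their images $Z'$ in $\Hur_n(G/N)$. It inherits labels and actions of $\mathcal W$ and $F$. We claim that replacing $\Hur$ by $Y$ in \eqref{E:Burnside} changes the sum by $O(q^{(1-\delta)n})$. Part (1) then follows from Lemma~\ref{L:components}(2) and positivity. Part (2) follows from Lemma~\ref{L:fixed}, since each $Z'$ is then $\PConf_n$.

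It suffices to prove the claim for \eqref{E:basic}, since for large $q$ the factor $e^{Cn}$ is absorbed by decreasing $\delta$. Up to a global sign, \eqref{E:basic} is the trace function of an equivariant sheaf $\mathcal V$ that is constant on each $\Hur_{\mathbf g}$. Its fiber is the sum of the spaces $\bigotimes_j(\varrho_{i(j)})_{g_j}$ over the colorings $j\mapsto i(j)$ with $n_i$ indices of color $i$. It is twisted by the sign character on the colors with $\epsilon_i=-1$.

This fiber and its dual have bases of pure tensors. The colors with $n_i<\epsilon'n$ contain at most $Cn/\log(1/\epsilon')$ indices in total. So, by the pigeonhole principle, for each basis tensor and each $G$-conjugacy class in $c$ there are $\gg n$ indices having the same color, the same label in that class, and the same basis vector. The tensor is fixed by the corresponding group $\mathfrak A$. By Lemma~\ref{L:components}(4), the cokernel of $H^i(Y_{\mathbf g})\hookrightarrow H^i(\Hur_{\mathbf g})$ has no $\mathfrak A$-invariants for $i<\delta'n$, where $\delta'>0$ is fixed. There is therefore no nonzero equivariant map from the dual of $\mathcal V$ to this cokernel. Hence $H^i(Y,\mathcal V)^{\mathcal W}=H^i(\Hur,\mathcal V)^{\mathcal W}$ for $i<\delta'n$.

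In all degrees, both sides are the cohomology of the braid group with coefficients of dimension $e^{O(n)}$. The braid group has a classifying space with $2^{n-1}$ cells, so their total dimensions are $e^{O(n)}$. By the trace formula, Poincar\'e duality and Deligne's bounds, the difference of the two sums is at most $e^{O(n)}q^{n-\delta'n/2}$. This proves the claim.
\end{proof}

\section{Counting with arbitrary weights}\label{S:weights}

\subsection{An upper bound}

For weights $z_i$, put
\[
F_G(z_1,\dots,z_r;n_1,\dots,n_r)=q^{-\sum n_i}\sum_{\deg D_i=n_i}\ \sum_f\ \prod_iz_i(f|D_i).
\]
Here the $D_i$ are pairwise coprime, and $f$ ranges over the connected covers unramified outside their product. Put $W_z(x)=\exp\sum_{d\le x}\bar z(d)/d$.

\begin{proposition}\label{P:upper}
Fix $G$, an integer $Z\geq1$, and a generating weight $z_0$. The following bounds are uniform in large $q$, in $m,x\geq1$, and in weights $z,z'$ with values in $[0,Z]$.
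\begin{enumerate}
\item If $z$ is supported on ramified types and $z+z'\ge z_0$, then $\sum_{n\le m}F_G(z,z';m,n)\ll W_{z+z'}(m)/m$.
\item If $z\ge z_0$, then $\sum_{n\le x}F_G(z;n)\ll W_z(x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $G=1$, part (1) is empty and part (2) follows from the Euler product. We deduce (1) from (2) for proper quotients of $G$, and then deduce (2) from (1). In (1) we may assume that $m$ is large.

\emph{A majorant.} Let $\mathcal R_i$ be the set of primes with degree in $(2^{-i-1}m,2^{-i}m]$. Call a polynomial of degree at most $m$ \emph{regular} if it has at most $i$ primes in each $\mathcal R_i$. Let $T$ be a large integer, to be chosen later. With $y=2^{-j}m$, put
\[
h_j(d)=3Z(1-e^{-d/y})+5TZ(e^{-d/y}-e^{-2d/y}).
\]
Then $h_j\ge0$ everywhere, $h_j\ge Z$ for $d>y/2$, and $h_j\ge TZ$ on $\mathcal R_j$. Moreover
\begin{equation}\label{E:h}
\sum_{d\le2m}h_j(d)/d\le3Zj+O_{T,Z}(1).
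\end{equation}
Given $D$ of degree at most $m$, let $j\geq0$ be the largest integer such that $D$ has at least $j$ primes in $\mathcal R_j$. The primes of $D$ in the $\mathcal R_i$ with $i>j$ have regular product. Hence
\[
z(f|D)\le\sum_{j\le\log_2m}T^{-j}\Psi_j,\qquad
\Psi_j=\sum_{\substack{D=ab\\ a\text{ regular}}}z(f|a)\,h_j(f|b)\le(z+h_j)(f|D).
\]

Each $\Psi_j$ has bounded complexity. Indeed, $h_j$ is a signed sum of boundedly many functions $e^{-sd}$ with $s\ge0$, so the factor $b$ needs boundedly many colors in \eqref{E:basic}. The factor $a$ has $O(\log^2m)$ primes, whose degrees $d$ satisfy $\sum d\log(2m/d)\ll m\sum_ii^22^{-i}\ll m$. Fix these degrees and expand $z$ in traces at each prime. Then detect each prime $v$ of degree $d$ by the identity $\one_{v\text{ prime}}=d^{-1}\sum_{v=v_1v_2}(-1)^{\omega(v_1)}\deg v_2$, which is valid for squarefree $v$. The coefficients have total size $e^{O(\log^3m)}$.

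\emph{Proof of (1).} Consider the polynomial of degree $m$ carrying the weight $z$. Some orbit $c\ne\{1\}$ is the inertia on a part $D_1$ of it of degree $n_1\ge m/|G|$. Put $z_1=z\one_c$, $z_2=z-z_1$ and $z_3=z'$. We must sum $F_G(z_1,z_2,z_3;n_1,m-n_1,n_3)$ over these $n_1$ and over $n_3\le m$.

Apply the majorant to each of the three factors, keeping the inertia on $D_1$ in $c$. Then apply Proposition~\ref{P:count}(1) with $N=\langle c\rangle$. Up to a total error $O(m^2q^{-\delta m})$, we are left with the sum over $j_1,j_2,j_3,n_1,n_3$ of
\[
T^{-j_1-j_2-j_3}F_{G/N}(w_1,w_2,w_3;n_1,m-n_1,n_3),
\]
where $w_1=\pi_*(z_1+h_{j_1}\one_c)$ and $w_i=\pi_*(z_i+h_{j_i})$ for $i=2,3$. The weight $w_1$ is bounded and supported on unramified types. Write $1=\sum_{v\mid D_1}\deg v/n_1$, delete $v$ from $D_1$, and sum over $v$. This gives
\[
F_{G/N}(w_1,w_2,w_3;n_1,n_2,n_3)\ll\frac1m\sum_{n<n_1}F_{G/N}(w_1,w_2,w_3;n,n_2,n_3).
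\]
By (2) for $G/N$ and by \eqref{E:h}, the sum over $n_1$ and $n_3$ is
\[
\ll\frac1mW_{w_1+w_2+w_3}(2m)\ll_T\frac1mW_{z+z'}(m)\,e^{3Z|G|(j_1+j_2+j_3)}.
\]
Choosing $T>e^{3Z|G|}$ makes the sum over the $j_i$ converge.

\emph{Proof of (2).} Write $z=z_{\mathrm r}+z_{\mathrm u}$ for its ramified and unramified parts. Fix $f$, with ramification divisor of degree $m\le x$. The sum over the unramified part of $D$ is at most $\prod(1+z_{\mathrm u}(f_v)q^{-\deg v})$, over the unramified primes of degree at most $x$. Weil's form of the Chebotarev theorem gives
\[
\sum_{\deg v=d}z_{\mathrm u}(f_v)q^{-d}\le\bar z_{\mathrm u}(d)/d+O(mq^{-d/2}).
\]
So the primes of degree greater than $m/2Z$ contribute $\ll W_{z_{\mathrm u}}(x)/W_{z_{\mathrm u}}(m)$. In the expansion of the product over the other primes, the mean degree is at most $m/2$. So the terms of degree at most $m$ account for at least half of it. By (1), the sum in (2) is
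\[
\ll W_{z_{\mathrm u}}(x)\sum_{m\le x}W_{z_{\mathrm r}}(m)/m.
\]
Since $z\ge z_0$, we have $W_{z_{\mathrm r}}(m)\ll(m/x)^\delta W_{z_{\mathrm r}}(x)$ for some fixed $\delta>0$. This gives (2).
\end{proof}

\subsection{The asymptotic formula}

A \emph{family} $\cF=(G,z,z')$ consists of nonnegative periodic weights with disjoint supports, where $z\ne0$ is supported on ramified types. Its members are triples $(D,D',f)$, where $D$ and $D'$ are coprime, $\deg D=m$, $\deg D'\le m$, and $f$ is connected and unramified outside $DD'$. We call the primes of $D'$ \emph{auxiliary}. They are needed only in the proof of Proposition~\ref{P:characters}. Elsewhere $z'=0$ and $D'=1$. For a weight $\psi$ we abbreviate $\psi(f|DD')$ to $\psi(f)$.

For a periodic function $a(d)=\sum_{\xi^M=1}\hat a(\xi)\xi^d$, put
\[
C(a)=\frac1{(\hat a(1)-1)!}\prod_{\xi\ne1}(1-\xi)^{-\hat a(\xi)},
\]
where the factorial is defined by the gamma function. Let $\kappa_0$ be the mean of $\bar z$. We give a member of $\cF$ the mass
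\[
\frac{z(f|D)\,z'(f|D')}{q^{\deg DD'}\,\mathcal N},\qquad
\mathcal N=C(\bar z)m^{\kappa_0-1}\sum_{\deg D''\le m}\ \prod_{v\mid D''}\frac{\bar z'(\deg v)}{q^{\deg v}}.
\]
We write $\int_\cF$ for the resulting integral. A property holds \emph{almost always} if it fails on a set of mass $o(1)$. We have $\mathcal N\asymp W_{z+z'}(m)/m$, so the total mass is bounded. It is zero unless $z+z'$ is generating.

Take types modulo a period $M$, and define a measure on them by $\rho(\tau)=(z+z')(\tau)/(M|G|)$. Let $\nu(f)$ be the sum over $v\mid DD'$ of the uniform probability measure on the equivalence class of $f_v$. Put
\[
x(f)=\frac{\nu(f)-\rho\log m}{\sqrt{\log m}}.
\]
Let $\mathbf x$ be the random signed measure that gives the equivalence classes independent centered Gaussian masses, with variances given by $\rho$. A \emph{test function} $\varphi$ is a bounded function that is continuous at $\mathbf x$ almost surely. We write $\varphi(f)$ for $\varphi(x(f))$.

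\begin{theorem}\label{T:count}
Suppose $z+z'$ is generating. Let $\psi$ be a periodic weight of absolute value $1$ and let $\varphi$ be a test function. Then
\[
\int_\cF\psi\varphi\longrightarrow\frac{\mathbb E\varphi(\mathbf x)}{|H^1(G^+,\mu)|}\sum_{(\beta,\xi)}\xi^{\hat m}.
\]
The sum is over $\beta\in H^2(G^+,\mu)$ and roots of unity $\xi$ such that $\psi(\tau)\e(\beta(\tau))$ equals $\xi^{\deg\tau}$ on the support of $z$ and equals $1$ on the support of $z'$.
\end{theorem}

\begin{proof}
By L\'evy's continuity theorem, applied first with $\psi=1$ to obtain tightness, it suffices to treat $\varphi(x)=e^{i\langle x,\theta\rangle}$ for a real periodic weight $\theta$. Up to a constant phase, this replaces $\psi$ by the weight $\psi_m=\psi e^{i\theta/\sqrt{\log m}}$.

Let $c$ be the set of nontrivial inertia elements in the support. We first discard two sets. The first is the set on which some orbit in $c$ has total degree less than $2\epsilon m$. On it, nothing changes if we halve the weights of that orbit in degrees at least $2\epsilon m$. So Proposition~\ref{P:upper} bounds its mass by $O(\epsilon^\delta)$ for a fixed $\delta>0$. The second is the set on which $DD'$ has more than $i$ primes in $\mathcal R_i$ for some $i>J$. Doubling the weights on $\mathcal R_i$ bounds its mass by $O(\sum_{i>J}2^{-i})$. The same bounds hold for these terms on the right side of Proposition~\ref{P:count}(2), by deleting one prime as in the proof above and using the Euler product.

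On the complement of the second set, our summand has complexity bounded in terms of $J$, by the argument given for regular polynomials. Apply Proposition~\ref{P:count}(2), and then let $\epsilon\to0$ and $J\to\infty$. We conclude that we may replace the count by the full right side of that formula.

Fix $\beta$, and let $a,a'$ be the pushforwards to the trivial group of $z\psi_m\e(\beta)$ and $z'\psi_m\e(\beta)$. Before division by $\mathcal N|H^1(G^+,\mu)|$, the term for $\beta$ is the coefficient of $X^mY^m$ in
\[
\frac1{1-Y}\prod_v\Bigl(1+a(\deg v)(X/q)^{\deg v}+a'(\deg v)(Y/q)^{\deg v}\Bigr).
\]
The product equals $\prod_\xi(1-\xi X)^{-\hat a(\xi)}(1-\xi Y)^{-\hat a'(\xi)}$ times a function that is holomorphic and equal to $1+O(1/q)$ for $|X|,|Y|\le2$. We extract coefficients by Darboux's method. The singularity at $(\xi^{-1},1)$ contributes $\xi^m m^{\hat a(\xi)+\hat a'(1)-1}$ times a constant depending continuously on $a$ and $a'$. Here
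\[
\hat a(\xi)=\sum_{z(\tau)>0}\rho(\tau)\psi_m(\tau)\e(\beta(\tau))\xi^{-\deg\tau},
\]
and similarly for $\hat a'(1)$. If $(\beta,\xi)$ is not one of the pairs in the statement, the real part of the exponent falls short by a fixed amount, and the contribution is $o(\mathcal N)$. If it is, we expand $\psi_m$ to second order. After division by $\mathcal N$, the contribution is
\[
\xi^m\exp\Bigl(i\sqrt{\log m}\,\langle\rho,\theta\rangle-\tfrac12\langle\rho,\theta^2\rangle+o(1)\Bigr),
\]
as required.
\end{proof}

In particular, almost always every class of types in the support occurs at some prime.

\section{Moments of lifting problems}\label{S:moments}

Fix a family $\cF=(B,z,z')$ with $z+z'$ generating, and a lifting problem $P=(G\to B,A)$ such that $A_B$ is the support of $z+z'$. A \emph{density} is a periodic weight $y\ge0$, supported on $A$, whose pushforward to $B$ is $1$ on $A_B$. Let $y_Q$ be its pushforward to an intermediate quotient $Q$. Multiplying $z$ and $z'$ by $y$ gives a family $\cF_y$ for $G$ with the same $\mathcal N$, and we write $\rho_y$ for its measure on types. For any function $\Psi$ we have
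\begin{equation}\label{E:plant}
\int_\cF\ \sum_{f\text{ connected lift}}y(f)\Psi(f)=\int_{\cF_y}\Psi .
\end{equation}
If the pushforward of $y$ is only bounded by $1$, then Proposition~\ref{P:upper} still gives $\int_\cF\sum_fy(f)=O(1)$.

In the rest of this section $y$ is positive on $A$. For a test function $\varphi$ on $\cF_y$, put $Z_\varphi(f_0)=\sum_fy(f)\varphi(f)$, summed over the connected lifts of $f_0$. Let $\varphi_*$ be the conditional expectation of $\varphi(\mathbf x)$ given the image of $\mathbf x$ in $B$.

\begin{lemma}\label{L:first}
Let $E_0=\ker(E\to H^3(B^+,\mu))$. If $A$ is generating and $\varphi$ is bounded and continuous, then
\[
\int_\cF Z_\varphi=\gamma\sum_{\eta\in E_0}\int_\cF\e(\ob(\eta))\varphi_*+o(1).
\]
\end{lemma}

\begin{proof}
Each $\eta\in E_0$ comes from a class $\beta_\eta\in H^2(G^+,\mu)$ whose weight is constant on the fibers of $A\to A_B$. Then $\ob(\eta)=\sum_v\beta_\eta(\tau_v)$. So Theorem~\ref{T:count} evaluates both sides. On the left it gives a sum over pairs $(\beta,\xi)$ for $G$. On the right it gives a sum over triples $(\eta,\beta_0,\xi)$, with $\beta_0\in H^2(B^+,\mu)$, such that $(\beta_\eta+\beta_0,\xi)$ is such a pair. Each pair arises from $|\ker(H^2(B^+,\mu)\to H^2(G^+,\mu))|$ triples. By the five-term exact sequence, this number is $\gamma^{-1}|H^1(B^+,\mu)|/|H^1(G^+,\mu)|$.
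\end{proof}

For a positive periodic weight $w$, we have $\log w(f)=\langle\nu(f),\log w\rangle$. Accordingly, we say that $w$ is \emph{small at $x$} if
\[
\langle\rho_y\log m+x\sqrt{\log m},\ \log w\rangle\to-\infty,
\]
and \emph{large at $x$} if $1/w$ is small at $x$. Jensen's inequality gives $\langle\rho_y,\log(y_Q\lambda_Q)\rangle\ge0$, with equality only if $y_Q\lambda_Q=1$ on $A_Q$. Therefore
\begin{equation}\label{E:Jensen}
\text{if }y_Q\text{ is small at }x,\text{ then }\lambda_Q\text{ is large at }x.
\end{equation}
Let $U$ be the set of $x$ at which $y_Q$ is small for every intermediate $Q\ne B$. It is an open polyhedral cone.

\begin{lemma}\label{L:second}
Suppose $U\ne\emptyset$, and let $\varphi$ be continuous with compact support in $U$. Then $A$ and $A^{(2)}$ are generating, and $E(P^{(2)})=E^2$. Moreover, the pairs of connected lifts $(f_1,f_2)$ that do not form a connected $G^{(2)}$-cover contribute $o(1)$ to $\int_\cF Z_{|\varphi|}^2$.
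\end{lemma}

\begin{proof}
By \eqref{E:Jensen}, at a point of $U$ every $\lambda_Q$ with $Q\ne B$ is large. So $\cB=0$ by Lemma~\ref{L:duality}, and $E(P^{(2)})=E^2$ by Lemma~\ref{L:Kunneth}.

If the inertia of a type in $A_Q$ is determined by the image of the type in $B$, then $\lambda_Q\le1$, so $Q=B$. The allowed inertia generates a normal subgroup $G_0$ of $G$ that surjects onto $B$. Applying this remark to $G/(G_0\cap H)$ shows that $G_0=G$. The inertia in $A^{(2)}$ then generates a subgroup containing the diagonal, which has the form $G\times_QG$. The remark applies to this $Q$ as well, so $A^{(2)}$ is generating.

By Goursat's lemma, a disconnected pair has image $G\times_QG$, where $Q\ne B$ is an intermediate quotient of the second factor and the first factor maps onto $Q$ in some way. On this group, the weight $y(\tau_1)y(\tau_2)/y_Q(\tau_2)$ has pushforward at most $1$. Since $y_Q(f_2)\to0$ uniformly on the support of $\varphi$, these pairs contribute $o(1)$.
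\end{proof}

A \emph{character} of a family is a function $\chi(f)=\psi(f)\e(\ob(f)(\eta))$, where $\psi$ is a periodic weight with values in roots of unity and $\eta\in E(P)$ for some lifting problem $P$ over the family. Characters have finite order and are also defined on disconnected covers. Taking fiber products of lifting problems shows that they are closed under multiplication and under pullback along surjections of groups. The next result plays the role of the equidistribution of the Artin--Verdier class in \cite{SW}. Its proof expresses a character as a product of local terms on a larger cover, as in the decomposition formula of \cite{CKKPY}.

\begin{proposition}\label{P:characters}
Let $\chi$ be a character of $\cF=(B,z,0)$. Then either $\int_\cF\chi\varphi\to0$ for every test function $\varphi$, or $\chi$ is eventually equal to a fixed constant on all covers, connected or not, with $\deg D=m$ and types in the support of $z$.
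\end{proposition}

\begin{proof}
Let $\eta=(\alpha,\beta)$ be the class defining $\chi$. If $\alpha$ is a coboundary, then $\chi$ is given by a weight. Either the sum in Theorem~\ref{T:count} is empty, or reciprocity gives $\chi=\xi^m$.

Suppose that $\alpha$ is not a coboundary. Add auxiliary primes, with weight $z'=T$ on all unramified types. On forgetting $D'$, the new measure is at most the old one, by the definition of $\mathcal N$. The two total masses have the same limit by Theorem~\ref{T:count}. So we may compute in the new family.

Let $G'$ be given by Lemma~\ref{L:auxiliary}, allow all lifts, and use the density $y=1/\lambda_{G'}$. The fibers of the allowed set are cosets, so $y_Q=1/\lambda_Q$. For $Q\neq B$ we have $\lambda_Q\ge1$ on unramified types, and $\lambda_Q>1$ on $(1,\sigma^d)$ for highly divisible $d$. So for large $T$, the cone $U$ is the whole space. Also $E=0$ for this problem, by Lemma~\ref{L:auxiliary}(3). Lemmas~\ref{L:first} and \ref{L:second} now give $\int(Z_\varphi-\gamma\varphi_*)^2\to0$ for real, continuous, compactly supported $\varphi$. By \eqref{E:plant}, it suffices to show that $\int_{\cF_y}\chi\varphi\to0$.

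Write $\alpha=d\beta'$ on $G'^+$, and let $f$ be a lift of $f_0$ to $G'$. Applying reciprocity to $\vartheta-f^*\beta'$ gives
\[
\ob(f_0)(\eta)=\sum_{v\mid D}\inv(\tau_v^*\beta-f_v^*\beta')+\sum_{v\mid D'}\inv(u_v^*\beta'-f_v^*\beta'),
\]
where $u_v$ is any unramified lift to $G'$. So on $\cF_y$ the character is given by a periodic weight. Suppose that the sum in Theorem~\ref{T:count} had a term $(\beta'',\xi)$. The condition at the auxiliary primes says that $(\alpha,\beta'-\beta'')$ vanishes on all pairs of lifts of each unramified type. Lemma~\ref{L:auxiliary}(3) then makes $\alpha$ a coboundary, a contradiction.
\end{proof}

\begin{corollary}\label{C:moments}
Suppose $z'=0$. If $A$ is generating and $\varphi$ is bounded and continuous, then
\[
\int_\cF Z_\varphi=\gamma|E|\int_\cF\one_{\ob=0}\,\varphi_*+o(1).
\]
If $\varphi$ is continuous with compact support in $U$, then $\int_\cF\bigl|Z_\varphi-\gamma|E|\one_{\ob=0}\,\varphi_*\bigr|^2\to0$.
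\end{corollary}

\begin{proof}
By the preceding proof, adding the terms with $\eta\in E-E_0$ to Lemma~\ref{L:first} changes the sum by $o(1)$. This gives the first formula. For the second, we may take $\varphi$ real. Lemma~\ref{L:second} and the first formula for $P^{(2)}$ give
\[
\int Z_\varphi^2=\gamma^2|E|^2\int\one_{\ob=0}\,\varphi_*^2+o(1),
\]
because the two Gaussians are conditionally independent given their common image. The function $Z_\varphi$ vanishes unless $\ob=0$, so the first formula also evaluates the cross term. Expanding the square gives the result.
\end{proof}

\section{Measures from truncated moments}\label{S:measures}

From now on $z'=0$ and $\sigma$ acts trivially on all groups. We keep the notation $\cF$ and $P$, and assume $G\ne B$.

\subsection{Problems with no critical quotient}

Fix a period $M$ for $z$ and $A$. The densities of period $M$ form a compact convex set. A density $y$ defines a random allowed lift $\tau$ of each $\tau_0$, with probabilities $y(\tau)/|H|$. Put
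\[
\delta_Q(y)=-\langle\rho_y,\log y_Q\rangle=\sum_{\tau_0}\rho(\tau_0)\bigl(\mathsf H(\tau_Q\mid\tau_0)-\log|H_Q|\bigr),
\qquad\Delta(P)=\max_y\min_{Q\ne B}\delta_Q(y).
\]

\begin{lemma}\label{L:negative}
If $\Delta(P)<0$, then almost always there is no connected lift.
\end{lemma}

\begin{proof}
For each density $y$ there are a quotient $Q$ and a positive density $y'$ near $y$ with $\langle\rho_y,\log y'_Q\rangle>0$. This condition is open in $y$. By compactness, finitely many pairs $(Q,y')$ suffice, with a uniform lower bound $2\epsilon$. Almost always $\nu(f_0)/\log m=\rho+o(1)$. Then for every lift $f$, the measure $\nu(f)/\log m$ is within $o(1)$ of some $\rho_y$. So $y'_Q(f)\ge m^\epsilon$ for one of our pairs. By \eqref{E:plant} for $Q$, the $f_0$ having such a connected lift to $Q$ have mass $O(m^{-\epsilon})$.
\end{proof}

\begin{lemma}\label{L:positive}
If $\Delta(P)\ge0$, there is a density $y$, positive on $A$, with $\delta_Q(y)\ge0$ for all $Q$.
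\end{lemma}

\begin{proof}
Take any $y$ with all $\delta_Q(y)\ge0$. Let $\mathcal Q$ be the set of $Q$ such that $\delta_Q(y)=0$ and $y_Q>0$ on $A_Q$. It contains $B$. For $Q_1,Q_2\in\mathcal Q$, submodularity of entropy gives
\[
\delta_{Q_1\vee Q_2}+\delta_{Q_1\wedge Q_2}\le\delta_{Q_1}+\delta_{Q_2}=0.
\]
So equality holds, and $\tau_{Q_1}$ and $\tau_{Q_2}$ are conditionally independent given $\tau_{Q_1\wedge Q_2}$. Hence every type in $A_{Q_1\vee Q_2}$ has positive probability, and $Q_1\vee Q_2\in\mathcal Q$. Thus $\mathcal Q$ has a largest element $Q_0$.

Choose a positive density $y'$ with $y'_{Q_0}=y_{Q_0}$, and replace $y$ by $(1-\epsilon)y+\epsilon y'$. This does not change $\delta_Q$ when $Q$ is a quotient of $Q_0$. For any other $Q$, either $\delta_Q(y)>0$, or $y_Q$ vanishes somewhere on $A_Q$. In the latter case $\delta_Q$ increases by $\gg\epsilon\log(1/\epsilon)$. So any small $\epsilon$ works.
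\end{proof}

A \emph{selector} $\iota$ is a $\{0,1\}$-valued function of finitely many characters of lifts. Let $X_{P,\iota}(f_0)$ be the number of connected lifts $f$ with $\iota(f)=1$.

\begin{proposition}\label{P:noncritical}
Suppose that $\Delta(P)\ge0$ and that $P$ has no critical quotient. Take $y$ as in Lemma~\ref{L:positive}, and let $U_B$ be the image of $U$ in $B$. For each selector $\iota$ there is a selector $\iota'$, constant on the lifts of each $f_0$, with the following property. For every fixed $T$, almost always:
\begin{enumerate}
\item if $x(f_0)\notin U_B$ or $\ob(f_0)\ne0$, there is no connected lift;
\item otherwise there is a connected lift, and $X_{P,\iota}\geq T$ if $\iota'=1$, while $X_{P,\iota}=0$ if $\iota'=0$.
\end{enumerate}
If $\iota=1$, then $\iota'=1$.
\end{proposition}

\begin{proof}
For $Q\ne B$, the function $\log y_Q$ is not identically zero on $A_Q$, since otherwise $Q$ would be critical. By Theorem~\ref{T:count}, $|\log y_Q(f)|\to\infty$ in measure on $\cF_{y_Q}$. So by \eqref{E:plant}, the $f_0$ having a connected lift to $Q$ with $y_Q(f)\ge1$ have mass at most
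\[
\int_{\cF_{y_Q}}y_Q^{-1}\one_{y_Q\ge1}=o(1).
\]
Thus almost always every connected lift $f$ has $y_Q(f)<1$ for all $Q\neq B$. Since all $\delta_Q\geq0$, this implies $x(f)\in U$. That proves (1).

The cone $U_B$ is open and convex, so its boundary has measure zero. For each compact subset of $U_B$ there is a continuous $\varphi\ge0$, compactly supported in $U$, with $\varphi_*>0$ on that subset. By Corollary~\ref{C:moments}, almost always $Z_\varphi\gg1$ when $x(f_0)$ lies in the subset and $\ob(f_0)=0$. Each term of $Z_\varphi$ is $o(1)$, because $y=y_G$ is small on $U$. So the number of lifts tends to infinity.

Let $\mathcal X$ be a finite abelian group indexing the products of the characters in $\iota$. Each lift gives a point of its dual. Let $\mathcal X_0$ be the subgroup of characters that are eventually constant on the lifts of each $f_0$. For $\chi\notin\mathcal X_0$, apply Proposition~\ref{P:characters} to $\chi(f_1)\overline{\chi(f_2)}$ on $G^{(2)}$. This character is not eventually constant, since it equals $1$ when $f_1=f_2$. With Lemma~\ref{L:second}, it follows that $\sum_fy(f)\varphi(f)\chi(f)\to0$ in $L^2(\cF)$.

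So the lifts of $f_0$ give points in a single coset of $\mathcal X_0^\perp$, and $Z_\varphi$ is asymptotically divided equally among the points of that coset. Take $\iota'$ to be the maximum of $\iota$ on the coset.
\end{proof}

\subsection{Minimal critical problems}

Now suppose that $G$ is critical and that no strict intermediate quotient is critical. We use the density $y=\one_A$. Let $\cF_r$ be the corresponding family for $G^{(r)}$.

Call a connected lift \emph{good} if $y_Q(f)\le\epsilon_m$ for every strict $Q$, where $\epsilon_m=\exp(-(\log m)^{1/4})$. Let $X$ be the number of good lifts. An $r$-tuple of lifts is \emph{independent} if it forms a connected $G^{(r)}$-cover. Let $I_r$ be the number of independent $r$-tuples of good lifts. Let $\Theta_l$ be the set of surjections $G^{(l)}\to G$ over $B$ that take $A^{(l)}$ into $A$, and put $a_l=|\Theta_l|$. Then $0=a_0<a_1<a_2<\cdots$.

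\begin{lemma}\label{L:structure}
Every moment $\int_\cF X^r$ is bounded. Almost always, all connected lifts are good, and there is an integer $l$, called the \emph{rank}, with the following properties. Every maximal independent tuple $\mathbf f$ has length $l$, the connected lifts are the covers $\theta\mathbf f$ with $\theta\in\Theta_l$, and
\[
X=a_l,\qquad I_r=\prod_{i<r}(X-a_i).
\]
\end{lemma}

\begin{proof}
For strict $Q$ the function $\log y_Q$ is nonzero. So the lifts with $\epsilon_m<y_Q(f)<1/\epsilon_m$ have mass $o(1)$ in $\cF_1$. By \eqref{E:plant} for $Q$, lifts with $y_Q(f)\ge1/\epsilon_m$ exist only on a set of mass $O(\epsilon_m)$. Hence almost always all connected lifts are good.

Let $f_1,\dots,f_r$ be good, and let $G_i$ be the image of the first $i$ of them. By Goursat's lemma, $G_i=G_{i-1}\times_{Q_i}G$ for an intermediate quotient $Q_i$. On the allowed types of $G_r$, the weight $\prod_iy_{Q_i}(\tau_i)^{-1}$ has pushforward at most $1$. Now $y_{Q_i}(f_i)$ equals $1$ if $Q_i$ is $B$ or $G$, and is at most $\epsilon_m$ otherwise. So the tuples with a given image contribute $O(1)$ to $\int X^r$, and they contribute $O(\epsilon_m)$ if some $Q_i$ is strict.

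In particular $X$ is bounded in measure. Almost always, therefore, each connected lift either factors through a given independent $i$-tuple or extends it to an independent tuple. By Theorem~\ref{T:count} for $\cF_i$, almost always each independent $i$-tuple exhibits every class of types in $A^{(i)}$. So exactly $a_i$ connected lifts factor through it. The remaining statements follow.
\end{proof}

Let $M_r=\limsup\int_\cF I_r$. We may assume that there is a point $x$ at which $y_Q$ is small for every strict $Q$, since otherwise $M_1=0$ and there are almost always no lifts.

In the rest of this subsection, $E$ and $\gamma$ refer to the problem $G^{(2)}\to G$ over $\cF_1$. That problem has the same group $\cB$ as $P$. Corollary~\ref{C:moments} and Lemma~\ref{L:Kunneth} give
\begin{equation}\label{E:Mr}
M_r\ll(\gamma|E|)^{r-1}|\cB|^{\binom{r-1}2}.
\end{equation}

Suppose $\cB\ne0$. By \eqref{E:Jensen}, $\lambda_Q$ is large at $x$ for every strict $Q$, while $\lambda_G=1$. So Lemma~\ref{L:duality} shows that $H$ is abelian, that every nonzero $b\in\cB$ is perfect, and that the allowed types are described by self-dual subgroups $L$. Let $\kappa$ be the ring of equivariant endomorphisms of $H$ preserving every $L$. For fixed $b\neq0$, the map $a\mapsto b(a\,\cdot,\cdot)$ is a bijection $\kappa\to\cB$. So every nonzero element of $\kappa$ is invertible, and $\kappa$ is a finite field.

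Let $S$ be the group of cocycles $G^+\to H$ whose class on each allowed type lies in $L$. Let $S_0$ be the kernel of evaluation at $\sigma$, which is a map $S\to H^G$.

\begin{lemma}\label{L:growth}
Suppose $\cB\neq0$. Then $a_l\ge|S_0|(|\kappa|^{l-1}-1)$ and $\gamma|E|\le|S_0||\kappa|$. If equality holds in the second bound, then $G$ acts trivially on $H$, evaluation at $\sigma$ maps $S$ onto $H$, and each element of $\cB$ is the commutator pairing of an element of $E$.
\end{lemma}

\begin{proof}
Write $G^{(l)}=H^{l-1}\rtimes G$. For $c\in S_0$ and a nonzero vector $(k_i)\in\kappa^{l-1}$, the map $((h_i),g)\mapsto(\sum k_ih_i+c(g))g$ lies in $\Theta_l$. This gives the first bound.

Pull back an element of $E$ along the addition map $H^2\rtimes G\to H\rtimes G$. Lemma~\ref{L:Kunneth} shows that its commutator pairing lies in $\cB$. By \eqref{E:HS} and the self-duality of the $L$, the kernel of $E\to\cB$ is isomorphic to $S$ modulo coboundaries. This has order $|S||H^G|/|H|$. Since $H^\vee\cong H$, we have $\gamma=1/|H^G|$. Hence $\gamma|E|\le|\kappa||S|/|H|\le|\kappa||S_0|$, with the stated conditions for equality.
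\end{proof}

We call the case of equality \emph{borderline}. In this case the moments grow too fast to determine the distribution of the rank, and we need its parity. The argument follows the method of \cite{PR,KMR}.

\begin{lemma}\label{L:parity}
In the borderline case, almost always the following holds for every connected lift $f_1$. The parity of the rank is a fixed function of the numbers, modulo $2$, of primes at which $f_1$ has each class of types.
\end{lemma}

\begin{proof}
Let $\Sel$ be the $\kappa$-vector space of homomorphisms $c\colon\pi_1(\mathbb P^1-D)\to H$ with $c_v\in L_v$ for all $v\mid D$. Extend $f_1$ to a maximal independent tuple $\mathbf f$ of length $l$. We claim that almost always
\[
\Sel=S\oplus\bigoplus_{i=2}^l\kappa\,(f_i-f_1).
\]
Given $c\in\Sel$, subtract an element of $S$ so that $c$ kills Frobenius at $\infty$. Then $cf_1$ is a lift, possibly disconnected. Let $H'=c(\ker\mathbf f)$. By maximality, $H'\ne H$. Suppose $H'\neq0$, so that $Q=G/H'$ is strict. The allowed fibers are cosets, so $y_Q$ depends only on the type in $B$, and $y_Q(cf_1)=y_Q(f_1)\le\epsilon_m$. As in Lemma~\ref{L:structure}, such tuples $(\mathbf f,cf_1)$ have total mass $O(\epsilon_m)$ for each $l$. So almost always $H'=0$, and $c$ factors through $H^{l-1}\times G^+$. Since all allowed classes occur, the claim follows. It remains to find the parity of $\dim\Sel$.

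Let $\ell$ be the characteristic of $\kappa$. A nonzero $b\in\cB$ is equivariant and $H$ is a trivial module, so $\mu_\ell\subset\F_q$. Every pairing in $\cB$ is alternating. Hence $b$ is the trace of a perfect alternating $\kappa$-bilinear form. This form gives a symmetric $\kappa$-valued pairing on $V=\bigoplus_{v\mid D}H^1(k_v,H)$. Write $H$ as a sum of two isotropic subspaces, so that $V=V_1\oplus V_2$, and put $\mathfrak q(x_1+x_2)=\langle x_1,x_2\rangle$. The unramified subspace $\cU$ is maximal isotropic for $\mathfrak q$. So is the image $\cG$ of the global homomorphisms, by Poitou--Tate duality and reciprocity. The space $\cL=\bigoplus L_v$ is its own orthogonal complement. If $\ell$ is odd, it is isotropic for $\mathfrak q$, and we put $w=0$.

If $\ell=2$, choose an element of $E$ with commutator pairing $b$. By \eqref{E:HS}, it differs from the cup product class defining $\tr\mathfrak q$ by a class $w\in H^1(G^+,H)$. We view $w$ as an element of $\cG$ through $f_1$. Then $\tr(\mathfrak q(x)+\langle x,w\rangle)=0$ on $\cL$. Replacing $x$ by its scalar multiples gives $\mathfrak q(x)=\langle x,w\rangle^2$ on $\cL$.

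In both cases $\cL'=(\cL\cap w^\perp)+\kappa w$ is maximal isotropic for $\mathfrak q$. The maximal isotropic subspaces form two families, so
\[
\dim(\cG\cap\cL')+\dim(\cL'\cap\cU)+\dim(\cU\cap\cG)\equiv\dim\cU\pmod2.
\]
Take the period large, and assume that every allowed class occurs. Then the kernel of $\Sel\to\cG\cap\cL$ and the space $\cU\cap\cG$ come from constant field extensions, and have fixed dimensions. We have $\cG\cap\cL'=(\cG\cap\cL)+\kappa w$, and whether $w\in\cL$ is fixed.

Finally, $\cL'\cap\cU$ is obtained from $(\cL+\kappa w)\cap\cU$ by imposing $\langle\cdot,w\rangle=0$. The latter space is $\bigoplus_v(L_v\cap H^1_{\mathrm{unr}})$, enlarged by at most one vector whose components depend only on the local types. Whether that vector exists is fixed, as is whether $w$ pairs trivially with the direct sum. The pairing of that vector with $w$ is a sum of local terms in characteristic $2$. So the parity of $\dim(\cL'\cap\cU)$ depends only on the stated numbers modulo $2$. The same holds for $\dim\cU$, and the lemma follows.
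\end{proof}

\begin{proposition}\label{P:interpolation}
For each $j\ge1$ and $\epsilon>0$ there are a polynomial $p$ and a selector $\iota$ such that
\[
\limsup\int_\cF\ \sum_{\mathbf f}\bigl|\one_{X=a_j}-\iota(f_1)p(X)\bigr|<\epsilon,
\]
where $\mathbf f$ ranges over the independent $j$-tuples of good lifts.
\end{proposition}

\begin{proof}
All moments of $X$ are bounded, so we may ignore the exceptional sets of Lemmas~\ref{L:structure} and \ref{L:parity}. Outside the borderline case, take $\iota=1$ and $p(X)=\prod_{j<i<r}(X-a_i)/(a_j-a_i)$. The integrand vanishes unless the rank is at least $r$. So the limit superior is at most
\[
M_r\Big/\prod_{j<i\le r}(a_i-a_j).
\]
If $\cB=0$, the numerator is at most exponential in $r$ and the denominator is at least $(r-j)!$. If $\cB\ne0$, the denominator is $\gg_j|S_0|^r|\kappa|^{\binom r2}$. By \eqref{E:Mr}, the ratio is then $\ll_j(\gamma|E|/|S_0||\kappa|)^r$. In both cases it tends to $0$ as $r\to\infty$.

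In the borderline case, Lemma~\ref{L:parity} gives a selector $\iota$ that detects whether the rank has the parity of $j$. Take $p(X)=\prod_{i=1}^s(X-a_{j+2i})/(a_j-a_{j+2i})$. The limit superior is at most
\[
M_{j+s}\Big/\prod_{i\le s}(a_{j+2i}-a_j)\le e^{O_j(s)}|\kappa|^{s^2/2-s^2},
\]
which tends to $0$ as $s\to\infty$.
\end{proof}

\subsection{The convergence theorem}

\begin{theorem}\label{T:general}
Let $\cF$ be a family with $z'=0$. Let $X_i=X_{P_i,\iota_i}$, for $1\leq i\le s$, be the counts for lifting problems over $\cF$ with selectors. For every continuous function $\Phi$ on $\overline{\mathbb N}^s$, character $\chi$ and test function $\varphi$, the integral $\int_\cF\Phi(X_1,\dots,X_s)\chi\varphi$ converges.
\end{theorem}

\begin{proof}
We induct, for all families at once, on the largest order of a kernel and then on the number of problems attaining it. The case $s=0$ follows from Theorem~\ref{T:count} and Proposition~\ref{P:characters}.

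We first note how a count behaves under pullback. Let $f_0'$ be a connected $B'$-cover lifting $f_0$, in a family whose support maps into that of $\cF$. The connected lifts of $f_0$ to $G$ correspond to the connected lifts of $f_0'$ to the subgroups of $G\times_BB'$ that surject onto both factors. One of these subgroups has kernel $H$ over $B'$, and the others have smaller kernels. If some type in the support has no allowed lift to such a subgroup, its count is almost always zero and we omit it. Addition is continuous on $\overline{\mathbb N}$. So pulling back a list of problems never increases the largest order, or the number of problems attaining it.

Let $P_1$ have the largest kernel. If that kernel is trivial, then $X_1$ is a linear combination of characters, and we are done by induction. If $\Delta(P_1)<0$, we may replace $X_1$ by $0$.

Suppose next that $\Delta(P_1)\geq0$ and that $P_1$ has no critical quotient. By Proposition~\ref{P:noncritical}, our integral equals, up to $o(1)$,
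\[
\int_\cF\Phi(0,X_2,\dots)\chi\varphi+\int_\cF\one_{\ob=0}\,\iota'\,\bigl(\Phi(\infty,X_2,\dots)-\Phi(0,X_2,\dots)\bigr)\chi\,\varphi\one_{U_B}.
\]
The first term converges by induction. In the second, approximate $\varphi\one_{U_B}$ by functions $\tilde\varphi_*$, where $\tilde\varphi$ is continuous with compact support in $U$. By Corollary~\ref{C:moments}, we may replace $\one_{\ob=0}\tilde\varphi_*$ by $Z_{\tilde\varphi}/\gamma|E|$. By \eqref{E:plant}, we obtain an integral over $\cF_y$. It involves only characters, a test function, and the pullbacks of $P_2,\dots,P_s$. So it converges by induction.

Finally, let $Q$ be a minimal critical quotient of $P_1$. Apply the preceding subsection to $(Q\to B,A_Q)$. When the rank is $0$, we have $X_1=0$. So after subtracting $\Phi(0,X_2,\dots)$, we may assume that the integrand vanishes in rank $0$. The rank is bounded in measure, so it suffices to treat the set of rank $j$ for each $j\geq1$.

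On this set there are $\prod_{i<j}(a_j-a_i)$ independent $j$-tuples $\mathbf f$. For any one of them, $X_1$ is the sum over $\theta\in\Theta_j$ of the number of selected connected lifts of $\theta\mathbf f$ from $Q$ to $G$. Let $\Psi(\mathbf f)$ be the integrand with $X_1$ replaced by this sum. It is a bounded function on $\cF_j$. It involves the pullbacks of $P_2,\dots,P_s$ and problems with kernels smaller than that of $P_1$. We must show that $\int_\cF\one_{X=a_j}\sum_{\mathbf f}\Psi(\mathbf f)$ converges.

By Proposition~\ref{P:interpolation}, it suffices to do this with $\iota(f_1)p(X)$ in place of $\one_{X=a_j}$. By linearity we may take $p(X)=\prod_{j\le i<r}(X-a_i)$. By Lemma~\ref{L:structure}, the integral is then
\[
\int_{\cF_r}\one_{f_1,\dots,f_r\text{ good}}\ \iota(f_1)\Psi(f_1,\dots,f_j)+o(1).
\]
Almost always, the first factor agrees with the indicator of a fixed polyhedral cone in $x$, which is a test function. So the integral converges by induction.
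\end{proof}

\section{The main statements}\label{S:main}

Let $\cF_\Gamma$ be the family for $\Gamma$ with weight $1$ on all ramified types. It is a multiple of the counting measure on $E_\Gamma(q^m)$. If this set is nonempty, reciprocity gives $\xi^m=1$ for every pair $(\beta,\xi)$ in Theorem~\ref{T:count} with $\psi=1$. So either the total mass has a positive limit, or the set is eventually empty. For an extension $G\to\Gamma$, allow the types whose inertia has the same order as its image. The connected lifts are then exactly the surjections counted by $X_G$.

\begin{proof}[Proof of Theorem~\ref{T:main}]
We show that prescribing the Artin--Verdier class is a selector. Let $a$ be a cocycle representing a class in $H^3(H,\Z/n)$. A free pro-$\cP$ group has no cohomology in degree $3$, so $a=db$ on some $\cP$-group $\tilde H$ surjecting onto $H$. Embed $G$ in $H\wr\Gamma$ in the standard way, and let $G'$ be its preimage in $\tilde H\wr\Gamma$. Unramified local $H$-torsors lift to $\tilde H$, so every allowed type of $G$ lifts to an allowed type of $G'$.

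Projection to the identity coordinate makes $(a,b)$ a relative cocycle for the kernels of the maps from $G^+$ and $G'^+$ to $\Gamma$. Let $\eta\in H^3(G^+,G'^+;\mu)$ be its corestriction. Corestriction preserves local invariants, and allowed types are unramified over $K$. Hence $\eta\in E$. Moreover $\ob(f)(\eta)$ is the sum, over the places of $K$ above $D$, of the invariant of the difference between an unramified trivialization of $f^*a$ and a global one. By the localization sequence this is, up to sign, the image of $f^*a$ under $H^3(C,\mu_n)=\Z/n$ \cite[II.2]{Milne}.

So Theorem~\ref{T:general} applies to any finite set of the $X_{\mathbf G}$, which proves the first statement. For the union over $m\le b$, let $j\ge0$ be the least integer such that $\xi^{\hat m-j}=1$ for all the pairs above. The sets with $b-j<m\le b$ are eventually empty. By Proposition~\ref{P:upper}, those with $m<b-j$ make up a proportion $O(1/q)$. So the limit is the one for $\hat m-j$.

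Finally, let $H$ be any $\cP$-group. Restriction to the identity coordinate is an $|H|^{|\Gamma|-1}$-to-one map from the homomorphisms $\Gal(K^{\mathrm{un}}/k)\to H\wr\Gamma$ over $\Gamma$ onto the homomorphisms $\Gal(K^{\mathrm{un}}/K)\to H$. So the number of surjections onto $H$ is a fixed multiple of a finite sum of counts $X_G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:criterion}]
The first assertion holds because almost always every ramified class occurs. By Proposition~\ref{P:characters}, $\ob(K)$ becomes equidistributed on a coset of a subgroup of $\Hom(E,\Q/\Z)$, independently of $\mathbf x$. This gives $p_G$.

Entropy is concave, so the maximum defining $\Delta(G)$ is attained by a density, and $\Delta(G)$ is a positive multiple of $\Delta(P)$. Part (1) is Lemma~\ref{L:negative}. Part (3) follows from that lemma and Proposition~\ref{P:noncritical}. If $\Delta(G)>0$, some positive density has $\delta_Q>0$ for all $Q\neq\Gamma$. Then $U$ is the whole space, and there is no critical quotient by \eqref{E:Jensen}. This gives (2). Part (4) is Corollary~\ref{C:moments} with $y=1/\lambda_G$ and $\varphi=1$.
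\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sample}]
By compactness we may assume that $q\to\hat q$ and $m\to\hat m$, since the limits we find will not depend on $\hat q$ or $\hat m$.

For (1), take $G=H\times\Gamma$. The indicator of the types that are unramified in $H$ is a density with every $\delta_Q=0$. Each nontrivial quotient of $H$ contains the nontrivial image of an involution. So for each $Q\ne\Gamma$, this density vanishes somewhere on $A_Q$. Perturbing it as in Lemma~\ref{L:positive} gives $\Delta>0$. The obstruction vanishes, because the trivial homomorphism to $H$ gives a lift. Now apply Theorem~\ref{T:criterion}(2).

For (2), we normalize types so that Frobenius is trivial in $\Gamma$. An unramified $\SL_2(\F_5)$-extension of $K$ contains an $A_5$-extension. The Galois closure of the latter over $k$ has a group $G_0\subseteq A_5\wr\Gamma$, which is $A_5\wr\Gamma$, $S_5$ or $A_5\times\Gamma$. In these cases $\lambda_{G_0}$ is $1$, $1$ and $2$. We obtain a lift, possibly disconnected, to the preimage $G$ of $G_0$ in $\SL_2(\F_5)\wr\Gamma$. Put $Q=G/\langle(-1,-1)\rangle$, a central extension of $G_0$ by $\Z/2$. The allowed lifts to $G$ of an allowed type of $G_0$ exist and differ only by diagonal signs. So $A_Q\to A_{G_0}$ is a bijection and $\lambda_Q=\lambda_{G_0}/2$. The image of our lift in $Q$ is either $Q$ or a complement to $\Z/2$. A problem with $\lambda<1$ everywhere has $\Delta<0$, so Lemma~\ref{L:negative} excludes it almost always.

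For $A_5\wr\Gamma$ there is no complement, and $\lambda_Q=1/2$. For $S_5$ we again have $\lambda_Q=1/2$. The preimage in $G$ of a complement is a double cover of $S_5$ that is nonsplit over $A_5$. In it, lifts of $(12)$ and $(12)(34)$ do not commute, so $\lambda<1$ for the complement as well. This excludes both cases.

So let $G_0=A_5\times\Gamma$. Then $G=\{(a,\pm a)\}\rtimes\Gamma$ and $Q=A_5\times\Z/2\times\Gamma$, where the middle coordinate $\chi$ is the sign. The set $A_Q$ has $120$ types over each base type:
\begin{itemize}
\item $60$ with trivial inertia in $A_5$, on which $(\chi(g),\chi(\phi))=(0,0)$;
\item $30$ with nontrivial inertia in $A_5$ and cyclic image in $A_5$, with values $(1,0)$;
\item $30$ with noncyclic image in $A_5$, with values $(1,1)$.
\end{itemize}
Let $\chi_K$ be the nontrivial character of $\Gamma$. The complement $\chi=0$ is not generated by its allowed inertia, and the complement $\chi=\chi_K$ has $\lambda=1/2$. So almost always our lift to $Q$ is connected.

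Conversely, the problem $G\to Q$ has $\lambda=2$. Its group $E$ consists of the quadratic characters of $Q^+$ that vanish on all allowed types, so $E=0$. By Proposition~\ref{P:noncritical} and \eqref{E:plant}, almost always every connected lift to $Q$ has a connected lift to $G$. Thus we need the probability that there is a connected lift to $Q$.

The problem $Q\to\Gamma$ is critical. Its strict quotients $A_5\times\Gamma$ and $\Z/2\times\Gamma$ have conditional entropies $\log120$ and $\frac32\log2$. These exceed $\log60$ and $\log2$. So the problem is minimal critical, and goodness holds almost always on each $\cF_r$. Its kernel is nonabelian, so $\cB=0$. Also $\gamma=1/2$.

Let $\theta$ be the quadratic character of $\hat\Z$. By \eqref{E:HS}, the group $R$ has a basis consisting of $\chi\cup\chi_K$, $\chi\cup\theta$ and the class $\beta$ of $G\to Q$. The class $\beta$ vanishes on all allowed types. The classes $\chi\cup\chi_K$ and $\chi\cup(\chi_K+\theta)$ distinguish the values $(1,0)$ and $(1,1)$. The class $\chi\cup\theta$ distinguishes $(0,0)$ and $(1,0)$ in odd degree. So $E=\{0,\beta\}$ and $\ob=0$.

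Each $A_Q^{(r)}$ is generating. Corollary~\ref{C:moments} and Lemma~\ref{L:Kunneth} therefore show that the mean of $I_r$ tends to $(\gamma|E|)^r=1$. An element of $\Theta_l$ is determined by its $A_5$-component, because that component determines $\chi$ on inertia. This component can be any projection followed by any automorphism of $A_5$. So $a_l=120\,l$. By Lemma~\ref{L:structure}, the $r$th factorial moment of the limiting rank is $120^{-r}$. The limiting rank is thus Poisson with mean $1/120$, and it is positive with probability $1-e^{-1/120}$.
\end{proof}

\end{document}
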